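\documentclass{amsart}

\usepackage{amsthm, amssymb, amsmath}

\newcommand{\g}{\Gamma}
\newcommand{\f}{\mathcal F}
\newcommand{\vc}{\mathcal{VC}}
\newcommand{\fin}{\mathcal{FIN}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Out}{Out}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Roots and classifying spaces]{Roots of elements, classifying spaces, and cyclic homology.}
\author{Claude}
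\date{Autonomous unpublished manuscript}

\begin{abstract}
For $\g$ a countable torsion-free group, we bound the dimension of the classifying space with virtually cyclic isotropy in terms of the cohomological dimension of $\g$ and the behavior of roots in $\g$. No geometric hypothesis is made. When roots are unique and $\g$ does not contain $\Q$, we obtain the optimal bound $\cd(\g)+1$. We also deduce that every countable, virtually residually $p$ group of finite virtual cohomological dimension has a finite dimensional $E_{\vc}(\g)$. The proof rests on a theorem about quotients by normal subgroups of rank one. That theorem also gives Burghelea's conjecture for all residually finite groups of finite virtual cohomological dimension, and shows that a countable torsion-free group acting freely on a finite dimensional homotopy circle has finite cohomological dimension.
\end{abstract}

\maketitle

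\section{Introduction}

Given a discrete group $\g$ and a family $\f$ of its subgroups, the classifying space $E_{\f}(\g)$ is a $\g$-CW-complex with isotropy in $\f$ on which every member of $\f$ has contractible fixed set. We write $\gd_{\f}(\g)$ for the least dimension of such a complex, and $\cd_{\f}(\g)$ for the corresponding Bredon cohomological dimension. The two agree as soon as $\cd_{\f}(\g)\geq 3$. We will be concerned with the families $\fin$ and $\vc$ of finite and of virtually cyclic subgroups.

Many groups come with a natural finite dimensional model for $E_{\fin}(\g)$, whereas $E_{\vc}(\g)$ has to be built. Lafont and Ortiz \cite{LO07} showed how to do so in the presence of an adapted collection of subgroups, and applied this to relatively hyperbolic groups. Finite dimensional models are known for hyperbolic groups \cite{JL06}, virtually polycyclic groups \cite{LW12}, CAT(0) groups \cite{Lu09}, countable elementary amenable groups of finite Hirsch length \cite{DP14}, mapping class groups and finitely generated linear groups of positive characteristic \cite{DP15}, and $\Out(F_n)$ \cite{GS23}, among others. Each of these results uses the special structure of the groups involved.

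The interest in $E_{\vc}(\g)$ comes from the Farrell--Jones Conjecture \cite{FJ93}, which identifies the algebraic $K$-theory of a group ring with an equivariant homology theory evaluated on this space. The spectral sequence used for explicit computations, as in \cite{LO07}, has at most $\cd_{\vc}(\g)+1$ non-zero columns. L\"uck and Weiermann \cite{LW12} asked when $\gd_{\vc}(\g)\leq \gd_{\fin}(\g)+1$. Degrijse and Petrosyan \cite{DP14} showed that the difference can be arbitrarily large. The basic problem that remains is whether finiteness of $\gd_{\fin}(\g)$ forces finiteness of $\gd_{\vc}(\g)$.

The difficulty lies in the quotients $Z_\g(g)/\langle g\rangle$, where $Z_\g(g)$ is the centralizer of an element of infinite order. A finite dimensional $E_{\vc}(\g)$ gives finite dimensional proper classifying spaces for all of them. From finite dimensionality of $\g$, however, the Gysin sequence only shows that their cohomology is eventually periodic. The same quotients appear in Burghelea's computation of the cyclic homology of $\Q\g$ \cite{Bu85}. His conjecture says that, if $\g$ has a finite $K(\g,1)$, they contribute nothing to periodic cyclic homology. This too has been verified class by class; see \cite{E86}, \cite{Ji95}, \cite{EM20}.

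In this paper we give a general method for showing that such quotients are finite dimensional. Adjoining a central $p$-th root of $g$ multiplies the Euler class of the extension by $p$, and so kills it modulo $p$. It also enlarges the group only by finite index, so that Serre's theorem \cite{Se71} applies. This bounds the dimension modulo $p$. The high dimensional integral homology of the quotient is then $p$-divisible, and so the powers of the Euler class, being integral, must vanish on it. This bounds the rational dimension.

Section 2 collects what we need about dimensions and describes how roots are adjoined. In Section 3 we analyze the commensurator of an infinite cyclic subgroup. The bound for $\cd_{\vc}(\g)$ is obtained in Section 4, using a theorem on quotients which is proved in Section 5. Section 6 contains two further applications of that theorem.

To state the results we need two notions. An element $g\in\g$ of infinite order is \emph{divisible} if, for every prime power $q$, there is an $h\in Z_\g(g)$ such that $h^qg^{-1}$ has finite order. In a torsion-free group this means that $g$ is a $q$-th power for every prime power $q$. Next, let $C$ be an infinite cyclic subgroup of a torsion-free group $\g$. A prime $p$ \emph{branches at $C$} if $x^p=y^p$ for two distinct elements $x,y$ which generate subgroups commensurable with $C$. Let $\omega(\g)$ be the supremum, over all $C$, of the number of primes that branch at $C$. Thus $\omega(\g)=0$ exactly when $\g$ has unique roots.

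\begin{theorem}\label{main}
Let $\g$ be a countable torsion-free group with no divisible element. Then
\[
\cd_{\vc}(\g)\leq \cd(\g)+2\,\omega(\g)+1 .
\]
In particular, if $\g$ is a countable torsion-free group with unique roots and no subgroup isomorphic to $\Q$, then $\cd_{\vc}(\g)\leq\cd(\g)+1$.
\end{theorem}

The last bound is attained by $\Z^n$ for $n\geq2$ \cite{LW12}. Some dependence on $\omega(\g)$ is necessary, since the examples of \cite{DP14} are torsion-free and residually finite, and so have no divisible elements.

\begin{corollary}\label{resp}
Let $\g$ be a countable group of finite virtual cohomological dimension, and suppose that for some prime $p$ it has a subgroup of finite index which is residually a finite $p$-group. Then $\g$ has a finite dimensional model for $E_{\vc}(\g)$.
\end{corollary}

\begin{theorem}\label{burg}
Let $\g$ be a group with a finite dimensional model for $E_{\fin}(\g)$, and let $g\in\g$ be an element of infinite order which is not divisible. Then
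\[
\hd_{\Q}\big(Z_\g(g)/\langle g\rangle\big)\leq \hd_{\Q}(\g)-1 .
\]
If $\g$ is residually finite and of finite virtual cohomological dimension, this holds for every $g$ of infinite order, and so $\g$ satisfies Burghelea's conjecture.
\end{theorem}

\begin{theorem}\label{circle}
Let $W$ be a countable group acting freely and cellularly on a finite dimensional CW-complex homotopy equivalent to $S^1$. If the finite subgroups of $W$ have bounded order, then $W$ has a finite dimensional model for $E_{\fin}(W)$. In particular, if $W$ is torsion-free then $\cd(W)<\infty$.
\end{theorem}

Mislin and Talelli \cite{MT00} proved the last statement, for spheres of any dimension, when $W$ lies in Kropholler's class of hierarchically decomposable groups. For countable groups, Theorem \ref{circle} is the circle case of Talelli's conjecture that a torsion-free group with eventually periodic cohomology has finite cohomological dimension.

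We do not settle the finiteness problem, or Burghelea's conjecture, for all groups. The method says nothing about divisible elements, and Theorem \ref{main} says nothing when $\omega(\g)=\infty$. The first of these exceptions resembles the one in Linnell's work on the Bass conjecture \cite{Li83}.

\section{The dimension of $E_{\f}(\g)$}

Families of subgroups are closed under conjugation and under taking subgroups. For $H\leq\g$, we write $\f\cap H$ for the family of those members of $\f$ that lie in $H$. A \emph{left} (respectively \emph{right}) \emph{module} is a covariant (respectively contravariant) functor from the orbit category $\mathcal O_{\f}(\g)$ to abelian groups. A $\g$-CW-complex $X$ with isotropy in $\f$ has a chain complex $\underline C_*(X)\colon \g/H\mapsto C_*(X^H)$ of free right modules. For $X=E_{\f}(\g)$ it resolves the constant module $\underline\Z$. We set
\[
H_n^{\f}(\g;M)=\Tor_n(\underline\Z,M),\qquad H^n_{\f}(\g;M)=\Ext^n(\underline\Z,M),
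\]
and these groups define the dimensions $\hd_{\f}(\g)$ and $\cd_{\f}(\g)$. We will use the following standard facts; see \cite{Fl10} for a general account.

\begin{enumerate}
\item[(D1)] We have $\hd_{\f}\leq\cd_{\f}\leq\gd_{\f}\leq\max\{3,\cd_{\f}\}$ \cite{LM00}. If $\g$ and $\f$ are countable, then $\cd_{\f}(\g)\leq\hd_{\f}(\g)+1$ \cite{N04}, \cite{Fl10}.

\item[(D2)] If $\f$ is $\fin$ or $\vc$, and $H$ has finite index in $\g$, then $\gd_{\f}(\g)\leq[\g:H]\cdot\gd_{\f}(H)$. This is Serre's construction; see \cite[Theorem 2.4]{Lu00}.

\item[(D3)] If $\g$ is an ascending union of subgroups $\g_j$, and all members of $\f$ are finitely generated, then $\hd_{\f}(\g)\leq\sup_j\hd_{\f\cap\g_j}(\g_j)$. Indeed, the telescope of the spaces $\g\times_{\g_j}E_{\f\cap\g_j}(\g_j)$ is a model for $E_{\f}(\g)$.

\item[(D4)] Let $\pi\colon\g\to W$ be onto, and let $\mathcal G$ be a family of subgroups of $W$ containing $\pi(\f)$. Then
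\[
\hd_{\f}(\g)\leq\hd_{\mathcal G}(W)+\sup_{K\in\mathcal G}\hd_{\f\cap\pi^{-1}(K)}(\pi^{-1}(K)).
\]
This follows from the spectral sequence of \cite{MP02}.
\end{enumerate}

\subsection{Groups whose finite subgroups are cyclic.}

There are general bounds for $\cd_{\fin}$ in terms of lengths of chains of finite subgroups \cite{Lu00}, \cite{MP07}. We need a variant in which each prime is counted only once.

\begin{proposition}\label{cyclic}
Let $\Lambda$ have a torsion-free subgroup of finite index and of cohomological dimension at most $d$. Suppose that every finite subgroup of $\Lambda$ is cyclic, and that its order has at most $\omega$ distinct prime factors. Then $\cd_{\fin}(\Lambda)\leq d+\omega$.
\end{proposition}

\begin{proof}
By (D2) there is a finite dimensional model $X$ for $E_{\fin}(\Lambda)$. The finite subgroups of $\Lambda$ have bounded order. So every right module has a finite filtration, each of whose quotients is supported on the subgroups of a single order. For such a quotient $M$, the Bredon cochain complex is a product, over conjugacy classes of finite subgroups $H$, of the complexes
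\[
\Hom_{WH}\big(C_*(X^H,X^{>H}),\,M(\Lambda/H)\big).
\]
Here $WH=N_\Lambda(H)/H$, and $X^{>H}$ consists of the points whose isotropy group properly contains $H$. Every finite subgroup containing $H$ normalizes $H$. Hence $X^{>H}$ is the singular set of the $WH$-complex $X^H$, which is a model for $E_{\fin}(WH)$. The group $WH$ satisfies the same hypotheses as $\Lambda$.

It therefore suffices to show that $H^n_\Lambda(X,X^s;M)=0$ for $n>d+\omega$ and all $\Z\Lambda$-modules $M$, where $X^s$ is the singular set. Since $\Lambda$ acts freely off $X^s$, we may read this as Borel cohomology. It vanishes for $n>\dim X$. In the largest degree in which it is not identically zero, it is right exact in $M$, and so is non-zero on a free module. We may thus assume that $M$ is free.

For any subgroup $\Lambda'\leq\Lambda$, the module $M$ is then induced, and hence coinduced, from a torsion-free subgroup of finite index in $\Lambda'$. So $H^t(\Lambda';M)=0$ for $t>d$. In particular $H^n_\Lambda(X;M)=0$ for $n>d$.

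Now cover $X^s$ by the sets $X^P$, with $P$ of prime order. For distinct $P_0,\dots,P_s$, the intersection of the $X^{P_i}$ is contractible if the $P_i$ generate a finite group, and empty otherwise. In the first case their orders are distinct, so $s\leq\omega-1$. The Mayer--Vietoris spectral sequence of this cover has $E_1^{s,t}$ a product of groups $H^t(\Lambda';M)$, one for each orbit of $s$-simplices of the nerve. Hence $H^n_\Lambda(X^s;M)=0$ for $n>d+\omega-1$, and the exact sequence of the pair finishes the proof.
\end{proof}

\subsection{The Construction.}

\begin{definition}
A \emph{rank one extension} is an exact sequence of countable groups
\[
1\to A\to N\xrightarrow{\ \pi\ }W\to 1
\]
in which $A$ is a non-zero subgroup of $\Q$, and every element of finite order in $W$ acts trivially on $A$.
\end{definition}

The action of $W$ on $A$ extends uniquely to $\Q$. For a $W$-invariant subgroup $A'$ with $A\leq A'\leq\Q$, we define
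\[
N[A']=(A'\rtimes N)\big/\{(-a,a):a\in A\}.
\]
This group contains $N$ with index $[A':A]$, and $1\to A'\to N[A']\to W\to1$ is again a rank one extension. We think of it as the result of adjoining new roots of the elements of $A$.

Let $K\leq W$ be finite, and put $V=\pi^{-1}(K)$. Since $A$ is central in $V$, the transfer $V\to A$ divided by $|K|$ is a homomorphism $\lambda_K\colon V\to|K|^{-1}A$. It is the unique homomorphism $V\to\Q$ extending the inclusion of $A$.

\begin{lemma}\label{lift}
The subgroup $K$ is the image of a finite subgroup of $N[A']$ if and only if $\lambda_K(V)\subseteq A'$. That finite subgroup is then unique, and it centralizes $A'$.
\end{lemma}

\begin{proof}
The preimage of $K$ in $N[A']$ is $V'=A'V$, and $A'$ is central in it. The map $\lambda_K$ and the inclusion of $A'$ extend to a homomorphism $V'\to\Q$. Its kernel $F$ meets $A'$ trivially, so it embeds in $K$. It also contains every finite subgroup of $V'$. Finally, $F$ maps onto $K$ exactly when each $v\in V$ has $\lambda_K(v)\in A'$.
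\end{proof}

\section{The commensurators of the infinite cyclic subgroups of $\g$}

Throughout this section $\g$ is countable and torsion-free, and $C=\langle g\rangle$ is an infinite cyclic subgroup. We assume that the set $B$ of primes which branch at $C$ is finite, and we let $b$ be their product. An integer \emph{prime to $b$} is understood to be non-zero.

Let $N$ be the commensurator of $C$, and let $R\subseteq N$ be the set of elements of $\g$ having a non-zero power in $C$. Define $\lambda\colon R\to\Q$ by $\lambda(x)=c/a$ when $x^a=g^c$. On any abelian subgroup contained in $R$, this is an injective homomorphism. The group $N$ acts on $R$ by conjugation, and there is a homomorphism $\Delta\colon N\to\Q^\times$ with
\[
\lambda(nxn^{-1})=\Delta(n)\lambda(x).
\]
Note that $\Delta(x)=1$ for $x\in R$. Let $N^1$ be the kernel of the homomorphism $N\to\Z^B$ which records the valuations of $\Delta(n)$ at the primes in $B$.

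Our aim is to write $N^1$ as an ascending union of normalizers, in the spirit of \cite{DP14}. The subgroups being normalized will have rank one, but need not be cyclic. For $1\neq x\in R$, put
\[
I(x)=\{y\in R: y^m\in\langle x\rangle\text{ for some $m$ prime to $b$}\}.
\]
Clearly $I(x^m)=I(x)$ when $m$ is prime to $b$, and $nI(x)n^{-1}=I(nxn^{-1})$ for $n\in N$.

\begin{lemma}\label{roots}
Let $x,y\in R$.
\begin{enumerate}
\item If $x^m=y^m$ with $m$ prime to $b$, then $x=y$.
\item If $\lambda(x)=\lambda(y)$, then $x^{b^j}=y^{b^j}$ for some $j\geq 0$.
\item If $x\neq1$, then $I(x)$ is an abelian subgroup of $\g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), cancel the prime factors of $m$ one at a time; none of them branches at $C$. In (2) we have $x^k=y^k$ for some $k\geq1$, and by (1) we may remove from $k$ all prime factors outside $B$.

For (3), observe that an element $z$ commuting with $y^m$, for $m$ prime to $b$, commutes with $y$. This is (1) applied to $y$ and $zyz^{-1}$. Hence anything that commutes with $x$ commutes with all of $I(x)$. This applies first to $x$ itself, and then to each element of $I(x)$. So the elements of $I(x)$ commute, and it follows that they form a subgroup.
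\end{proof}

For $j\geq0$ we now set
\[
g_j=g^{b^j},\qquad A_j=I(g_j),\qquad N_j=N_\g(A_j),\qquad W_j=N_j/A_j,
\]
and we identify $A_j$ with a subgroup of $\Q$ by means of $\lambda$.

\begin{lemma}\label{union}
We have $N_0\leq N_1\leq\cdots$, and the union of these groups is $N^1$.
\end{lemma}

\begin{proof}
We claim that $n\in N_j$ if and only if
\[
ng_j^mn^{-1}=g_j^{m'}\quad\text{for some $m,m'$ prime to $b$.}
\]
If this holds, then $n\in N$ and $nA_jn^{-1}=I(g_j^{m'})=A_j$. Conversely, if $n\in N_j$, then $ng_jn^{-1}\in A_j$ gives such a relation with $m$ prime to $b$. So $\Delta(n)=m'/m$ is integral at each prime in $B$. The same is true of $\Delta(n^{-1})$, and hence $m'$ is prime to $b$ as well.

The claim shows that $N_j\leq N_{j+1}$ and $N_j\leq N^1$. If $n\in N^1$, write $\Delta(n)=m'/m$ with $m,m'$ prime to $b$. Then $\lambda(ng^mn^{-1})=\lambda(g^{m'})$, and Lemma \ref{roots}(2) shows that $n\in N_j$ for some $j$.
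\end{proof}

\begin{lemma}\label{finite}
Let $K\leq W_j$ be finite, with preimage $V\leq N_j$. Then $V$ is a locally cyclic group contained in $R$, the group $K$ is cyclic, and all prime factors of $|K|$ lie in $B$. In particular $1\to A_j\to N_j\to W_j\to1$ is a rank one extension, and $\lambda_K=\lambda|_V$.
\end{lemma}

\begin{proof}
Each element of $V$ has a non-zero power in $A_j$, so $V\subseteq R$. A finitely generated subgroup of $V$ meets $A_j$ in a finitely generated, hence cyclic, subgroup of finite index. Being torsion-free and virtually cyclic, it is cyclic. So $V$ is locally cyclic, and $K$ is cyclic. If $x\in V$ and $x^p\in A_j$ with $p\notin B$, then $x\in A_j$ by the definition of $A_j$. Thus $K$ has no element of order $p$. The last assertions hold because $V$ is abelian.
\end{proof}

\section{The bound for $\cd_{\vc}(\g)$}

For $\g$ torsion-free and $C\leq\g$ infinite cyclic, let $\f[C]$ be the family consisting of the trivial group and the cyclic subgroups commensurable with $C$. L\"uck and Weiermann \cite[Theorem 2.3]{LW12} showed that a model for $E_{\vc}(\g)$ is given by the double mapping cylinder of
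\[
E\g\longleftarrow\coprod_C\g\times_{N}EN\longrightarrow\coprod_C\g\times_{N}E_{\f[C]}(N).
\]
Here $C$ runs over representatives of the infinite cyclic subgroups up to commensurability and conjugacy, and $N$ is the commensurator of $C$. The Mayer--Vietoris sequence then gives
\begin{equation}\label{LW}
\cd_{\vc}(\g)\leq\max\Big\{\cd(\g)+1,\ \sup_C\cd_{\f[C]}(N)\Big\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $d=\cd(\g)$ and $\omega=\omega(\g)$ are finite. Fix $C$, and use the notation of Section 3, so that $|B|\leq\omega$. The main step is the following:

\begin{claim}\label{Wj}
For every $j$, we have $\hd_{\fin}(W_j)\leq d+\omega$.
\end{claim}

Let us first see how the theorem follows. The members of $\f[C]\cap N_j$ have finite image in $W_j$. By Lemma \ref{finite}, the preimage $V$ of a finite subgroup of $W_j$ is an ascending union of members of $\f[C]$, so $\hd_{\f[C]\cap V}(V)=0$ by (D3). From (D4) and Claim \ref{Wj} we get $\hd_{\f[C]\cap N_j}(N_j)\leq d+\omega$. By Lemma \ref{union} and (D3), the same bound holds for $N^1$.

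The quotient $N/N^1$ is free abelian of rank at most $\omega$, and every member of $\f[C]$ lies in $N^1$. Applying (D4) again, with the trivial family on $N/N^1$, gives $\hd_{\f[C]}(N)\leq d+2\omega$. Now (D1) and \eqref{LW} give the asserted inequality.

If $\g$ has unique roots, then $\omega=0$, and all the roots of $g$ lie in the subgroup $A_0\leq\Q$. So a divisible element $g$ would give $A_0=\Q$. This proves the second statement.

\begin{proof}[Proof of Claim \ref{Wj}]
Let $A'\leq\Q$ be generated by $\lambda(R\cap N_j)$. It is a $W_j$-invariant subgroup containing $A_j$. We will check three facts about the rank one extension $1\to A'\to N_j[A']\to W_j\to1$.

First, every finite subgroup of $W_j$ is the image of a finite subgroup of $N_j[A']$. This is immediate from Lemmas \ref{lift} and \ref{finite}.

Second, $A'\neq\Q$. Suppose otherwise, and let $q=p^a$ be a prime power. Then some $x\in R\cap N_j$ has $v_p(\lambda(x))\leq v_p(\lambda(g_j))-a$. The image of $x$ in $W_j$ has finite order, so $\langle x,g_j\rangle$ is cyclic by Lemma \ref{finite}. Since $\lambda$ embeds this group in $\Q$, the element $g_j$ is a $q$-th power in it. Thus $g_j$ is divisible, contrary to hypothesis.

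Third, $\hd_{\fin}(N_j[A'])\leq d+\omega$. By Lemma \ref{finite}, every element of $A'/A_j$ is killed by a power of $b$. So $N_j[A']$ is the ascending union of the groups
\[
\Lambda_k=N_j[A'\cap b^{-k}A_j].
\]
Each $\Lambda_k$ contains the torsion-free group $N_j$ with finite index, and $\cd(N_j)\leq d$. The finite subgroups of $\Lambda_k$ embed in $W_j$, so they are cyclic and their orders involve at most $\omega$ primes. Proposition \ref{cyclic} and (D3) give the bound.

These three facts are the hypotheses of Theorem \ref{quotient}(3), proved in the next section. It yields $\hd_{\fin}(W_j)\leq\hd_{\fin}(N_j[A'])\leq d+\omega$.
\end{proof}

This completes the proof of Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{resp}]
Choose a subgroup $\g'$ of finite index which is torsion-free and residually a finite $p$-group. For a prime $\ell\neq p$, the $\ell$-th power map is injective on every finite $p$-group, and hence on $\g'$. So $\omega(\g')\leq1$. An element which is a $p^a$-th power for all $a$ dies in every finite $p$-quotient, so $\g'$ has no divisible elements. Theorem \ref{main} gives $\gd_{\vc}(\g')\leq\cd(\g')+3$, and we conclude by (D2).
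\end{proof}

\begin{remark}
Corollary \ref{resp} treats in one stroke the finitely generated linear groups of finite virtual cohomological dimension, the mapping class groups, and $\Out(F_n)$; for the last two see \cite{P09}. It also applies to the outer automorphism group of every finitely generated right-angled Artin group, by \cite{CV09} and \cite{T13}. We do not know of an earlier proof in that case.
\end{remark}

\section{Dividing out a normal subgroup of rank one.}

In this section we fix a rank one extension $1\to A\to N\to W\to1$ with
\[
D=\hd_{\fin}(N)<\infty .
\]
Let $\f$ be the family of images in $W$ of the finite subgroups of $N$. We call a prime $p$ \emph{admissible} if the image of every finite subgroup of $N[p^{-1}A]$ also lies in $\f$. All modules are over $\mathcal O_{\f}(W)$ unless stated otherwise.

\begin{theorem}\label{quotient}
\begin{enumerate}
\item If $p$ is admissible, then $H_n^{\f}(W;M)=0$ for all $n>D$ and all left modules $M$ with $pM=0$.
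\item If some admissible prime $p$ has $pA\neq A$, then $H_n^{\f}(W;M)=0$ for all $n>D$ and all left modules $M$ with values in $\Q$-vector spaces.
\item If $\f$ consists of all the finite subgroups of $W$, and $A\neq\Q$, then $\hd_{\fin}(W)\leq D$.
\end{enumerate}
\end{theorem}

We start by setting up a Gysin sequence. For ordinary rational homology, this is the tool used by Eckmann \cite{E86}.

Let $L$ be a $W$-module on which the members of $\f$ act trivially. It defines a right module $\underline L\colon W/K\mapsto L^K=L$, all of whose structure maps are invertible. Using their inverses, we can form the left module $L\otimes M\colon W/K\mapsto L\otimes M(W/K)$ for any left module $M$. For a right module $P$ there is a natural isomorphism
\begin{equation}\label{twist}
(P\otimes\underline L)\otimes_{\mathcal O}M\cong P\otimes_{\mathcal O}(L\otimes M),
\end{equation}
where the unadorned tensor products are taken objectwise. If $L$ is torsion-free, then tensoring with $\underline L$ is exact and takes free modules to flat ones. So \eqref{twist} holds for derived tensor products too. In particular $\Tor_n(\underline A,M)=H_n^{\f}(W;A\otimes M)$.

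Let $Y$ be a model for $E_{\fin}(N)$. The group $A$ acts freely on $Y$, and $E=Y/A$ is a $W$-CW-complex with isotropy in $\f$. Let $K\in\f$, and let $F\leq N$ be its unique finite lift, given by Lemma \ref{lift}. Then $E^K=Y^F/A$, which is a $K(A,1)$. Since $A$ is an ascending union of infinite cyclic groups, $H_t(A)=0$ for $t\geq2$. So $\underline C_*(E)$ has homology $\underline\Z$ in degree $0$, $\underline A$ in degree $1$, and no other. We obtain a distinguished triangle
\[
\underline A[1]\longrightarrow\underline C_*(E)\longrightarrow\underline\Z\xrightarrow{\ e\ }\underline A[2]
\]
in the derived category of right modules.

The $W$-orbits of cells of $E$ correspond to the $N$-orbits of cells of $Y$. Hence $\underline C_*(E)\otimes_{\mathcal O}M$ computes $H_*^{\fin}(N;M)$, where $M$ is pulled back to $N$. The triangle gives an exact sequence
\begin{equation}\label{gysin}
H_{n+2}^{\fin}(N;M)\to H_{n+2}^{\f}(W;M)\xrightarrow{\ e_*\ }H_n^{\f}(W;A\otimes M)\to H_{n+1}^{\fin}(N;M).
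\end{equation}
In particular, $e_*$ is onto for $n>D$.

\begin{proof}[Proof of Theorem \ref{quotient}(1)]
If $pA=A$, then $A\otimes M=0$, and \eqref{gysin} shows that $H_n^{\f}(W;M)\cong H_n^{\fin}(N;M)$. So assume that $pA\neq A$.

Put $N'=N[p^{-1}A]$. Since $p$ is admissible, the family attached to $N'$ is again $\f$. So we have a complex $E'$, a class $e'$, and a sequence \eqref{gysin} for $N'$, over the same orbit category. An $N$-map $E_{\fin}(N)\to E_{\fin}(N')$ induces a $W$-map $E\to E'$. On fixed sets this gives the identity on $H_0$ and the inclusion $\iota\colon A\to p^{-1}A$ on $H_1$. Therefore $e'=\iota\circ e$.

Because $pM=0$, the map $A\otimes M\to p^{-1}A\otimes M$ is zero. Thus $e'_*=0$, and
\[
H_n^{\fin}(N';M)\longrightarrow H_n^{\f}(W;M)
\]
is onto for every $n$. But $N$ has index $p$ in $N'$, so $\hd_{\fin}(N')$ is finite by (D1) and (D2). It follows that there is an $n_0$ such that $H_n^{\f}(W;M)=0$ for all $n\geq n_0$ and all $M$ with $pM=0$.

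Finally, $A/pA$ is one dimensional over $\mathbb F_p$. So every left module killed by $p$ has the form $A\otimes M$ with $pM=0$. For $n>D$, surjectivity of $e_*$ shows that vanishing in degree $n+2$ for all such modules implies vanishing in degree $n$. Descending induction from $n_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quotient}(2)]
Fix $j\geq 1$ with $2j>D$. Tensoring $e$ with the powers of $\underline A$ and composing, we obtain a morphism
\[
e^j\colon\underline\Z\longrightarrow\underline A[2]\longrightarrow\underline A^{\otimes2}[4]\longrightarrow\cdots\longrightarrow\underline A^{\otimes j}[2j],
\]
that is, a class in $H^{2j}_{\f}(W;\underline A^{\otimes j})$.

\begin{claim}\label{nilp}
The image of $e^j$ in $H^{2j}_{\f}(W;\underline A^{\otimes j}\otimes\Q)$ is zero.
\end{claim}

Assume the claim, and let $M$ take values in $\Q$-vector spaces. By \eqref{twist}, the map
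\[
H_{n+2j}^{\f}(W;M)\longrightarrow H_n^{\f}(W;A^{\otimes j}\otimes M)
\]
induced by $e^j$ is a composite of $j$ of the maps $e_*$. So it is onto for $n>D$. It depends only on the rationalization of $e^j$, so it is also zero. Since $A^{\otimes j}\otimes\Q$ is one dimensional, every left module of $\Q$-vector spaces has the form $A^{\otimes j}\otimes M$, and (2) follows.

\begin{proof}[Proof of Claim \ref{nilp}]
As $pA\neq A$, the localization $A\otimes\Z_{(p)}$ is a proper non-zero $\Z_{(p)}$-submodule of $\Q$. It is therefore free of rank one, and so is $L=A^{\otimes j}\otimes\Z_{(p)}$. Let $L^*$ be the dual $W$-module, let $X$ be a model for $E_{\f}(W)$, and put
\[
Q_*=C_*(X)\otimes_{\Z W}L^* .
\]
The isotropy groups act trivially on $L^*$, so $Q_*$ is a complex of free $\Z_{(p)}$-modules. The Bredon cochain complexes of $X$ with coefficients in $\underline L$ and in $\underline L\otimes\Q$ are $\Hom_{\Z_{(p)}}(Q_*,\Z_{(p)})$ and $\Hom_{\Z_{(p)}}(Q_*,\Q)$. In particular
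\[
H^{2j}_{\f}(W;\underline L\otimes\Q)=\Hom_{\Z_{(p)}}\big(H_{2j}(Q_*),\Q\big).
\]
The class we are considering comes from $H^{2j}_{\f}(W;\underline L)$. So the corresponding homomorphism $H_{2j}(Q_*)\to\Q$ takes its values in $\Z_{(p)}$.

On the other hand, $Q_*/pQ_*$ computes the Bredon homology of $W$ with coefficients in the left module $W/K\mapsto L^*/pL^*$. By part (1), we have $H_{2j}(Q_*/pQ_*)=0$. Hence multiplication by $p$ is onto on $H_{2j}(Q_*)$. A $p$-divisible group has no non-zero homomorphism to $\Z_{(p)}$, and the claim follows.
\end{proof}

This completes the proof of (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{quotient}(3)]
Every prime is now admissible. Since $A\neq\Q$, some prime $p$ has $pA\neq A$. Let $n>D$. By (1) and the long exact sequence, $H_n^{\f}(W;-)$ vanishes on left modules of finite exponent. It commutes with direct limits, so it vanishes on all torsion modules. If $M$ is torsion-free, there is an exact sequence
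\[
H_{n+1}^{\f}(W;M\otimes\Q/\Z)\to H_n^{\f}(W;M)\to H_n^{\f}(W;M\otimes\Q),
\]
and the right-hand term vanishes by (2). So $H_n^{\f}(W;M)=0$. An arbitrary left module is an extension of a torsion-free module by a torsion module, and we are done.
\end{proof}

\section{Centralizers and actions on homotopy circles}

In both of the remaining applications, $A=\langle g\rangle=\Z$ is central in $N$. For a finite subgroup $K\leq W$, the image of $\lambda_K$ is then $m(K)^{-1}\Z$, for a divisor $m(K)$ of $|K|$. By Lemma \ref{lift}, $K$ is the image of a finite subgroup of $N[k^{-1}\Z]$ if and only if $m(K)$ divides $k$.

\begin{proof}[Proof of Theorem \ref{burg}]
Homology commutes with directed unions. So it is enough to bound $\hd_{\Q}(W)$, where $W=N/\langle g\rangle$ and $N$ is a countable subgroup of $Z_\g(g)$ containing $g$.

Since $g$ is not divisible, there is a prime power $q=p^{a+1}$ such that $h^qg^{-1}$ has infinite order for all $h\in N$. Then $q$ divides none of the numbers $m(K)$. Indeed, if it did, some $h$ would have $\lambda_K(h)=1/q$, and $h^qg^{-1}$ would lie in the finite group $\ker\lambda_K$.

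Consider the rank one extension $1\to p^{-a}\Z\to N[p^{-a}\Z]\to W\to1$. By (D2), its middle term has a finite dimensional proper classifying space. The associated family $\f$ consists of those $K$ for which $m(K)$ divides $p^a$. Since $m(K)$ divides $p^{a+1}$ only if it divides $p^a$, the prime $p$ is admissible. So Theorem \ref{quotient}(2) applies.

Given a $\Q W$-module $M$, we apply it to the left module of coinvariants $W/K\mapsto M_K$. The rational chain complex of $E_{\f}(W)$ is a projective resolution of $\Q$ over $\Q W$, so the Bredon homology with these coefficients is $H_*(W;M)$. We conclude that $n=\hd_{\Q}(W)$ is finite. Choose $M$ with $H_n(W;M)\neq0$. The ordinary Gysin sequence gives $H_{n+1}(N;M)\cong H_n(W;M)$, and hence $n+1\leq\hd_{\Q}(\g)$.

Now let $\g$ be residually finite, with a torsion-free normal subgroup $\g'$ of finite index $r$ and finite cohomological dimension. By (D2), $\gd_{\fin}(\g)$ is finite. Suppose that $g$ is divisible. For each prime power $q$, write $h^q=gf$, with $h\in Z_\g(g)$ and $f$ of finite order. Then $f^r\in\g'$ is trivial, so $g^r=(h^r)^q$. In a finite group, an element which is a $q$-th power for every prime power $q$ is trivial. Hence $g^r=1$, which is impossible.

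Finally, by \cite{Bu85}, the summand of $HC_n(\Q\g)$ indexed by the conjugacy class of an element $g$ of infinite order is $H_n(Z_\g(g)/\langle g\rangle;\Q)$. We have shown that all these summands vanish for $n\geq\hd_{\Q}(\g)$. So they contribute nothing to periodic cyclic homology.
\end{proof}

\begin{remark}
In particular, if $\cd(\g)<\infty$ and $\g$ has no divisible elements, then
\[
HP_n(\Q\g)\cong\bigoplus_{i\in\Z}H_{n+2i}(\g;\Q).
\]
No restriction on branching is needed here.
\end{remark}

\begin{proof}[Proof of Theorem \ref{circle}]
Let $E$ be the given complex. By (D2), we may pass to a subgroup of index at most two and assume that $W$ acts trivially on $\pi_1(E)=\Z$. Then $N=\pi_1(E/W)$ is a central extension of $W$ by $\Z$. It acts freely on the universal cover of $E$, which is contractible and finite dimensional.

Let $k$ be a common multiple of the orders of the finite subgroups of $W$. Each of these subgroups is the image of a finite subgroup of $N[k^{-1}\Z]$, and this group has a finite dimensional proper classifying space by (D2). Theorem \ref{quotient}(3) shows that $\hd_{\fin}(W)$ is finite, and (D1) provides the desired model.
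\end{proof}

\begin{thebibliography}{MP07}

\bibitem[Bu85]{Bu85} D. Burghelea, \emph{The cyclic homology of the group rings}, Comment. Math. Helv. 60 (1985), 354--365.

\bibitem[CV09]{CV09} R. Charney and K. Vogtmann, \emph{Finiteness properties of automorphism groups of right-angled Artin groups}, Bull. Lond. Math. Soc. 41 (2009), 94--102.

\bibitem[DP14]{DP14} D. Degrijse and N. Petrosyan, \emph{Geometric dimension of groups for the family of virtually cyclic subgroups}, J. Topol. 7 (2014), 697--726.

\bibitem[DP15]{DP15} D. Degrijse and N. Petrosyan, \emph{Bredon cohomological dimensions for groups acting on CAT(0)-spaces}, Groups Geom. Dyn. 9 (2015), 1231--1265.

\bibitem[E86]{E86} B. Eckmann, \emph{Cyclic homology of groups and the Bass conjecture}, Comment. Math. Helv. 61 (1986), 193--202.

\bibitem[EM20]{EM20} A. Engel and M. Marcinkowski, \emph{Burghelea conjecture and asymptotic dimension of groups}, J. Topol. Anal. 12 (2020), 321--356.

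\bibitem[FJ93]{FJ93} F. T. Farrell and L. E. Jones, \emph{Isomorphism conjectures in algebraic $K$-theory}, J. Amer. Math. Soc. 6 (1993), 249--297.

\bibitem[Fl10]{Fl10} M. Fluch, \emph{On Bredon (co-)homological dimensions of groups}, Ph.D. thesis, arXiv:1009.4633.

\bibitem[GS23]{GS23} Y. Guerch and L. J. S\'anchez Salda\~na, \emph{Centralisers and the virtually cyclic dimension of $\Out(F_N)$}, preprint, 2023.

\bibitem[Ji95]{Ji95} R. Ji, \emph{Nilpotency of Connes' periodicity operator and the idempotent conjectures}, $K$-Theory 9 (1995), 59--76.

\bibitem[JL06]{JL06} D. Juan-Pineda and I. J. Leary, \emph{On classifying spaces for the family of virtually cyclic subgroups}, Contemp. Math. 407 (2006), 135--145.

\bibitem[LO07]{LO07} J.-F. Lafont and I. J. Ortiz, \emph{Relative hyperbolicity, classifying spaces, and lower algebraic $K$-theory}, Topology 46 (2007), 527--553.

\bibitem[Li83]{Li83} P. A. Linnell, \emph{Decomposition of augmentation ideals and relation modules}, Proc. London Math. Soc. 47 (1983), 83--127.

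\bibitem[Lu00]{Lu00} W. L\"uck, \emph{The type of the classifying space for a family of subgroups}, J. Pure Appl. Algebra 149 (2000), 177--203.

\bibitem[Lu09]{Lu09} W. L\"uck, \emph{On the classifying space of the family of virtually cyclic subgroups for CAT(0)-groups}, M\"unster J. Math. 2 (2009), 201--214.

\bibitem[LM00]{LM00} W. L\"uck and D. Meintrup, \emph{On the universal space for group actions with compact isotropy}, Contemp. Math. 258 (2000), 293--305.

\bibitem[LW12]{LW12} W. L\"uck and M. Weiermann, \emph{On the classifying space of the family of virtually cyclic subgroups}, Pure Appl. Math. Q. 8 (2012), 497--555.

\bibitem[MP02]{MP02} C. Mart\'inez-P\'erez, \emph{A spectral sequence in Bredon (co)homology}, J. Pure Appl. Algebra 176 (2002), 161--173.

\bibitem[MP07]{MP07} C. Mart\'inez-P\'erez, \emph{A bound for the Bredon cohomological dimension}, J. Group Theory 10 (2007), 731--747.

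\bibitem[MT00]{MT00} G. Mislin and O. Talelli, \emph{On groups which act freely and properly on finite dimensional homotopy spheres}, London Math. Soc. Lecture Note Ser. 275 (2000), 208--228.

\bibitem[N04]{N04} B. E. A. Nucinkis, \emph{On dimensions in Bredon homology}, Homology Homotopy Appl. 6 (2004), 33--47.

\bibitem[P09]{P09} L. Paris, \emph{Residual $p$ properties of mapping class groups and surface groups}, Trans. Amer. Math. Soc. 361 (2009), 2487--2507.

\bibitem[Se71]{Se71} J.-P. Serre, \emph{Cohomologie des groupes discrets}, Ann. of Math. Stud. 70 (1971), 77--169.

\bibitem[T13]{T13} E. Toinet, \emph{Conjugacy $p$-separability of right-angled Artin groups and applications}, Groups Geom. Dyn. 7 (2013), 751--790.

\end{thebibliography}

\end{document}
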